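\documentclass[11pt,leqno]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath,fullpage}
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}
\newcommand\eps{\varepsilon}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand\cA{\mathcal A}
\newcommand\cP{\mathcal P}
\newcommand\cQ{\mathcal Q}
\newcommand\cS{\mathcal S}
\newcommand\cN{\mathcal N}
\newcommand\cF{\mathcal F}
\newcommand\cI{\mathcal I}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Stability of Large Solitary Wave Trains\\ in Viscous Fluid Conduits and Magma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The conduit equation and the magma equations carry solitary waves that are robust in experiments and simulations but have no known variational characterization. Their nonlinear stability has been established only at small amplitude and for exponentially localized perturbations. We remove both restrictions. For all exponents in the physical range $2\le n\le5$, $0\le m\le1$, every solitary wave, and every well separated train of solitary waves ordered by speed, is orbitally and asymptotically stable in the energy space $H^1(\R)$. Reversibility reduces the spectral problem to the absence of embedded eigenvalues for the linearized equation and for its adjoint, and we exclude these by two virial arguments.
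\end{abstract}

\section{Introduction}

This paper concerns the long-time behavior of solutions of the magma equations
\begin{equation}\label{e:magma}
u_t+(u^n)_x-\left(u^n(u^{-m}u_t)_x\right)_x=0,\qquad u\to1\ \text{ as }|x|\to\infty .
\end{equation}
In geophysics $u>0$ is the porosity of partially molten rock \cite{SS84}, and the physically relevant exponents are
\begin{equation}\label{e:range}
2\le n\le5,\qquad 0\le m\le1 .
\end{equation}
We assume \eqref{e:range} throughout. The choice $(n,m)=(3,0)$ is the compaction model of Barcilon and Richter \cite{BR86}. The choice $(2,1)$ is the conduit equation \cite{OC86}, in which $u$ is the cross section of a column of buoyant fluid inside a much more viscous one.

Equation \eqref{e:magma} has a solitary wave for every speed $c>n$. Large solitary waves are observed to persist in the laboratory \cite{LHE14}, and trains of them form the front of conduit dispersive shock waves \cite{MLASH16}. It is therefore natural to ask whether the model makes them stable. The classical route to an answer is closed: the known conservation laws \cite{H96} do not have these waves as constrained critical points, and a Hamiltonian formulation is known only in the unphysical case $n+m=0$ \cite{SWR08}. The same difficulty arises for periodic waves, where Johnson and Perkins \cite{JP} proved that weak hyperbolicity of the Whitham system is necessary for spectral stability.

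The closest earlier result is due to Simpson and Weinstein \cite{SW08}. Following \cite{PW94,MW96}, they proved asymptotic stability of a single solitary wave with $c$ close to $n$, for perturbations that are small both in $H^1$ and in an exponentially weighted space. Their proposed extension to larger speeds in the range \eqref{e:range} rests on a numerical computation. Our main result, Theorem \ref{T:main}, gives orbital and asymptotic stability for all speeds, for all small $H^1$ perturbations, and for trains of any finite number of waves. We do not treat periodic waves or collisions.

The main work is spectral. As the speed increases, an eigenvalue can become unstable only by crossing the imaginary axis. Since there is no conserved quadratic form, the corresponding solution may radiate. We show that reversibility nevertheless forces either the linearized equation or its adjoint to have an exponentially decaying solution. Each alternative is then ruled out by its own virial argument. Both start from the idea, used by Martel \cite{M06}, of choosing a multiplier that carries the kernel to the adjoint kernel. Here that multiplier leaves an indefinite term, which we control with a monotone flux in the first case and remove by a change of potential in the second. The nonlinear argument adapts Mizumachi's device of subtracting a small solution \cite{Mi09,MPQ13} and the monotonicity method of Martel, Merle and Tsai \cite{MMT02}. For related results on trains, see \cite{EM04,Mi13}.

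Section \ref{S:basic} collects the facts we need about \eqref{e:magma} and its solitary waves, and Section \ref{S:results} states the theorems. The spectral analysis occupies Section \ref{S:spectral}, and the nonlinear analysis Section \ref{S:nonlinear}. Two elementary inequalities are proved in the Appendix.

\section{Basic Properties of the Magma Equations}\label{S:basic}

\subsection{Conservation Laws \& Weighted Estimates}

We use $w=\int_1^uy^{-m}dy$ as the unknown and write $\|\cdot\|$ for the $H^1(\R)$ norm. With $\cP=w_t$ and $1+\cQ=u^n(1-w_{xt})$, equation \eqref{e:magma} reads
\begin{equation}\label{e:system}
\cP_x+u^{-n}\cQ=1-u^{-n},\qquad \cQ_x+u^m\cP=0 .
\end{equation}
Fix a large $K$ and let $\mathcal O$ be the convex set of $w\in H^1$ with $\|w\|<K$ and $1/2<u<K$.

\begin{lemma}\label{L:S}
System \eqref{e:system} defines a smooth map $\cS=(\cP,\cQ):\mathcal O\to H^1\times H^1$ with $\cS(0)=0$. If $\omega_1,\omega_2>0$ and $\sup|\omega_i'/\omega_i|$ is small enough, depending on $K$, then
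\[
\|\omega_1D\cS(w)f\|\le C\|\omega_1f\|_{L^2},\qquad
\|\omega_1\omega_2D^2\cS(w)[f,g]\|\le C\|\omega_1f\|\,\|\omega_2g\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Replace the right sides of \eqref{e:system} by $(h_1,h_2)\in L^2\times L^2$. The system is uniquely solvable by Lax--Milgram. Multiply the equations by $\omega_1^2\cQ$ and $\omega_1^2\cP$, first truncating the weight, and add. This gives
\begin{equation}\label{e:elliptic}
\|\omega_1(\cP,\cQ)\|\le C\|\omega_1(h_1,h_2)\|_{L^2}.
\end{equation}
The derivative $D\cS f$ solves this system with sources that are bounded multiples of $f$. For $D^2\cS[f,g]$ the sources are bounded multiples of $fg$, $fD\cS g$ and $gD\cS f$. Both estimates follow from \eqref{e:elliptic} and $H^1\subset L^\infty$.
\end{proof}

Thus \eqref{e:magma} is the ordinary differential equation $w_t=\cP(w)$ in $H^1$; compare \cite{SSW07}. Let $B=\int_1^uy^{-n-m}dy$ and $\mathcal G=\int_1^uB\,dy$. Multiplying \eqref{e:magma} by $B$ gives the conservation law \cite{H96}
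\[
\mathfrak n_t+\mathfrak f_x=0,\qquad \mathfrak n=\mathcal G+\tfrac12w_x^2,\qquad \mathfrak f=B(1+\cQ)-w .
\]
We write $\cN(w)=\int\mathfrak n\,dx$. Note that $\mathcal G$ is a strictly convex function of $w$ in a neighborhood of $\{u\ge1\}$. For small $\alpha>0$ put
\[
\omega=\operatorname{sech}\alpha x,\qquad \vartheta=\tfrac12(1+\tanh\alpha x),\qquad\text{so that}\quad \vartheta'=\tfrac\alpha2\omega^2 .
\]

\begin{lemma}\label{L:flux}
Fix $c_\flat>n$ and take $\alpha,\delta$ small. There is $\kappa_1>0$ such that, if $w,\Psi\in\mathcal O$, $\|w-\Psi\|\le\delta$ and $c_\flat\le c\le K$, then
\[
\int\omega^2\left(\mathfrak f(w)-c\,\mathfrak n(w)\right)dx\le-\kappa_1\|\omega w\|^2+C\|\omega\Psi\| .
\]
The same holds for all translates of $\omega$.
\end{lemma}

\begin{proof}
Suppose $\Psi=0$. We have $B=w-\frac n2w^2+O(w^3)$ and $D\cQ(0)=n(1-\partial_x^2)^{-1}$, and the latter has norm at most $n/(1-\alpha)$ on $L^2(\omega^2dx)$. Hence $\int\omega^2\mathfrak f\le(\frac n2+O(\alpha+\delta))\int\omega^2w^2$, while $\mathfrak n\ge(\frac12-O(\delta))(w^2+w_x^2)$. This proves the claim. In general, Lemma \ref{L:S} shows that replacing $w$ by $w-\Psi$ changes each side by $O(\|\omega\Psi\|)$.
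\end{proof}

\subsection{Existence of Solitary Waves}

Let $u=\phi(x-ct)$, $w=\psi(x-ct)$ be a solitary wave. Put $s=n+m$, $k=n-1$, $\eta=1/c$, and define the following functions of $\phi\ge1$:
\begin{gather*}
v=\phi-1,\quad \tau=\frac v\phi,\quad M=\phi^m,\quad b=\phi^{-n},\quad \theta=\frac bM,\quad q=\frac{\phi^n-1}v,\\
\varpi^2=2\int_1^\phi(y-1)y^{-s}dy,\qquad p=\int_1^\phi(1-y^{-n})y^{-m}dy,\qquad \eta_*=\frac{\varpi^2}{2p}.
\end{gather*}
Then $\phi'=M\psi'$, and integrating \eqref{e:magma} gives
\begin{equation}\label{e:profile}
\psi''=W:=bv-\eta(1-b),\qquad (\psi')^2=R:=\varpi^2-2\eta p .
\end{equation}
We will also use
\[
V:=MW_\phi=Mb-a,\qquad a:=nMb\,(v+\eta)/\phi .
\]
The number $1/\eta_*$ is the mean of the increasing function $q$ against the weight $(y-1)y^{-s}$ on $(1,\phi)$. Thus $\eta_*$ decreases strictly from $1/n$ to $0$. For each $c>n$ we obtain a unique even solitary wave $\phi_c>1$, decreasing on $x>0$, whose crest is located by $\eta_*(\phi)=\eta$. It satisfies $v\asymp e^{-\gamma|x|}$ with $\gamma^2=1-n\eta$, and it depends smoothly on $c$ in spaces with smaller exponential weights.

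Our estimates are phrased in terms of
\[
X=\frac{\varpi^2}{\theta v^2},\quad E=\frac{v(1-b)}{Mp},\quad \varrho=\frac n{\phi q},\quad D=\eta_*q-1=\frac{XE}2-1,\quad L_\beta=\int_1^\phi y^{\beta-1}dy .
\]

\begin{lemma}\label{L:elem}
Let $\varkappa=\max(1,(n+3)/6)$. For $\phi>1$:
\begin{enumerate}
\item[(a)] $\min(1,s/3)\,\tau X\le X-1\le\max(1,s/3)\,\tau X$.
\item[(b)] $\tau X\ge L_\beta$ for $0\le\beta\le\min(1,s-2)$, and $X\ge M$.
\item[(c)] $\phi q_\phi/q\ge k\phi/(\phi+1)$ and $1-\frac{n+1}2\tau\le\varrho\le1-\tau$.
\item[(d)] $\max(1-m\tau,\,2-2\varkappa\tau)\le E\le2$. In particular $0<D\le X-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have
\begin{equation}\label{e:X}
X=2\int_0^1(1-y)(1-\tau y)^{-s}dy=\sum_{j\ge0}X_j\tau^j,\qquad X_0=1,
\end{equation}
and $X_j/X_{j-1}=(s+j-1)/(j+2)$ lies between $1$ and $s/3$.

(b) Since $X$ increases with $s$, take $s=2+\beta$. Then $\tau X/L_\beta$ is $2/\tau$ times the mean of $1-1/y$ against $y^{-1-\beta}dy$ on $(1,\phi)$. This mean is $\tau/2$ for $\beta=1$ and is larger for $\beta<1$. Also $L_m\ge\tau M$.

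(c) The quotient $q/(\phi+1)^k$ is a constant multiple of $\int_{-1}^1(1+yv/(\phi+1))^kdy$, which is nondecreasing by convexity. The bounds on $\varrho$ follow from $vq_\phi/q=n\tau+\varrho-1$ and $q\ge n$.

(d) Concavity of $1-b$ gives $p\ge v(1-b)/2M$. Next, $(v(1-b)/M)_\phi=(1+\varrho-m\tau)p_\phi$, and $1-m\tau$ is nonincreasing, so $E\ge1-m\tau$. Finally, while $\varkappa\tau<1$, part (c) gives
\[
\Big(\frac{v(1-b)}{M(1-\varkappa\tau)}\Big)_\phi=\Big(1+\varrho-m\tau+\frac{\varkappa\tau(1-\tau)}{1-\varkappa\tau}\Big)\frac{p_\phi}{1-\varkappa\tau}\ge2p_\phi.\qedhere
\]
\end{proof}

\begin{lemma}\label{L:slope}
For all $c>n$ we have $\partial_c\cN(\psi_c)>0$.
\end{lemma}

\begin{proof}
We first show that $\int p\,dx$ is nondecreasing in $c$. Regard $\eta_*$ and $b$ as functions of $p$, and let $\bar p$ be the value at the crest, which increases with $c$. By \eqref{e:profile},
\begin{equation}\label{e:intp}
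\int p\,dx=\sqrt{2\bar p}\int_0^1\frac{\sqrt{y\bar p}}{1-b(y\bar p)}\left(\frac{\bar p}{\eta_*(y\bar p)-\eta_*(\bar p)}\right)^{1/2}dy .
\end{equation}
The function $(1-b)^2$ is concave in $p$, since its derivative $2nMb/\phi$ decreases. So the first factor of the integrand is nondecreasing in $\bar p$. Next, $\eta_*(p)=\int_0^1dy/q(yp)$ and $-\partial_p(1/q)=Mq_\phi/(q^2(1-b))$. The formula $q=n\int_0^1(1+vy)^kdy$ gives $\phi q_{\phi\phi}\le(k-1)q_\phi$. Together with Lemma \ref{L:elem}(c), this shows that $Mq_\phi/q^2$ is nonincreasing. Hence $\eta_*$ is convex in $p$, and the second factor in \eqref{e:intp} is nondecreasing too.

Now let $\dot\psi=\partial_c\psi_c$. Differentiating \eqref{e:profile} gives $\psi'\dot\psi'-\psi''\dot\psi=\eta^2p$. Therefore $-\int\psi''\dot\psi>0$. Moreover, $\dot\psi/\psi'$ increases from $-\infty$ to $+\infty$ on $x>0$, so $\dot\psi$ is positive on some interval $|x|<x_*$ and negative outside its closure. The quotient $MB/(1-b)$ is nondecreasing in $\phi$. If $\lambda_*>0$ is its value at $x_*$, then
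\[
\partial_c\cN=\int(MB-\psi'')\dot\psi>\lambda_*\int(1-b)\dot\psi=\lambda_*\,\partial_c\!\int p\,dx\ge0.\qedhere
\]
\end{proof}

\section{The Stability Theorems}\label{S:results}

We can now state our main result. When $N=1$ it is to be read with $d=\infty$.

\begin{theorem}\label{T:main}
Assume \eqref{e:range}, and let $n<c_*<c_1^0<\dots<c_N^0$. There exist $\eps_0,\kappa_0,C>0$ with the following property. Suppose that $x_{j+1}^0-x_j^0\ge d>0$ for $1\le j<N$, and that
\[
\eps:=\Big\|u_0-1-\sum_j\big(\phi_{c_j^0}(\cdot-x_j^0)-1\big)\Big\|_{H^1}+e^{-\kappa_0d}\le\eps_0 .
\]
Then the solution of \eqref{e:magma} with data $u_0$ exists for all $t\ge0$. There are $C^1$ functions $x_j(t)$ and speeds $c_j^+$ such that $|c_j^+-c_j^0|\le C\eps$, $\dot x_j(t)\to c_j^+$, and
\begin{gather*}
\sup_{t\ge0}\Big\|u(t)-1-\sum_j\big(\phi_{c_j^0}(\cdot-x_j(t))-1\big)\Big\|_{H^1(\R)}\le C\eps,\\
\lim_{t\to\infty}\Big\|u(t)-1-\sum_j\big(\phi_{c_j^+}(\cdot-x_j(t))-1\big)\Big\|_{H^1(x>c_*t)}=0 .
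\end{gather*}
\end{theorem}

The proof rests on a linear statement. Let $L^2_\alpha$ and $H^1_\alpha$ be the spaces with weight $e^{\alpha x}$, and write $\|f\|_\alpha=\|e^{\alpha x}f\|$. In the frame of the wave, the linearization of $w_t=\cP(w)$ is generated by
\[
\cA_c=c\,\partial_x+D\cP(\psi_c),
\]
which we consider on $L^2_\alpha$ with domain $H^1_\alpha$.

\begin{theorem}\label{T:linear}
Assume \eqref{e:range}. Let $c>n$ and let $\alpha>0$ be sufficiently small. The only spectrum of $\cA_c$ in $\Re\lambda\ge0$ is the isolated eigenvalue $0$, whose generalized eigenspace is spanned by $\psi_c'$ and $\partial_c\psi_c$. If $\Pi$ is its spectral projection, there are $C,\beta_0>0$ such that
\[
\|e^{t\cA_c}(1-\Pi)f\|_\alpha\le Ce^{-\beta_0t}\|f\|_\alpha,\qquad t\ge0 .
\]
\end{theorem}

We use the following small amplitude result from \cite[Section 3]{SW08}: \emph{if $c-n>0$ is small enough, then for all sufficiently small $\alpha>0$ the linearization has no nonzero eigenvalue with $\Re\lambda\ge0$ in $L^2_\alpha$.} It is stated there for perturbations of $u$, which differ from perturbations of $w$ by the factor $M$.

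\section{Spectral Stability Theory}\label{S:spectral}

\subsection{Linearization \& Set Up}

Suppose $\cA_cf=\lambda f$ with $\lambda=c\nu\ne0$, and set $F=(Mf-c^{-1}D\cQ(\psi)f)/\nu$. Linearizing \eqref{e:system} gives
\begin{equation}\label{e:direct}
f''-\nu f'=Vf-\nu bF,\qquad F'=Mf .
\end{equation}
Exchanging $b$ and $M$ gives the problem
\begin{equation}\label{e:dual}
f''-\nu f'=Vf-\nu MF,\qquad F'=bf .
\end{equation}
This is the adjoint in the following sense. If $(F,f)$ solves \eqref{e:direct} and $(\tilde F,\tilde f)$ solves \eqref{e:dual} with $\nu$ replaced by $-\nu$, then the nondegenerate pairing
\begin{equation}\label{e:pairing}
\tilde ff'-\tilde f'f-\nu\tilde ff+\nu\tilde FF
\end{equation}
is independent of $x$.

As $|x|\to\infty$, both problems have solutions asymptotic to $e^{\zeta x}$, where
\begin{equation}\label{e:roots}
\nu=\zeta-(1-\gamma^2)\frac\zeta{1-\zeta^2}.
\end{equation}
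If $\Re\zeta=-\alpha$ with $0<\alpha\le\gamma$, then
\begin{equation}\label{e:ess}
\Re\nu\le-\alpha\,\frac{\gamma^2-\alpha^2}{1-\alpha^2},
\end{equation}
with equality only for real $\zeta$. For large real $\nu$ the roots are near $-1$, $1$ and $\nu$. It follows that, for $\Re\nu\ge0$ and $\nu\ne0$, one root has $\Re\zeta<-\gamma$ and the other two have $\Re\zeta\ge0$. For imaginary $\nu\ne0$ the roots are symmetric under $\zeta\mapsto-\bar\zeta$, so their real parts are $-\gamma',0,\gamma'$ with $\gamma'>\gamma$. Call a solution \emph{localized} if $F,f,f'=O(e^{-\gamma'|x|})$.

\begin{lemma}\label{L:reversible}
If $c\nu\in i\R\setminus\{0\}$ is an eigenvalue of $\cA_c$, then \eqref{e:direct} or \eqref{e:dual} has a nonzero localized solution.
\end{lemma}

\begin{proof}
The eigenfunction gives a solution $Y=(F,f)$ of \eqref{e:direct} that decays at $+\infty$ and is bounded at $-\infty$. Since the coefficients are even and $\bar\nu=-\nu$, the function $Y^\sharp(x)=(\bar F(-x),-\bar f(-x))$ is also a solution. If $Y$ and $Y^\sharp$ are proportional, then $Y$ is localized. Otherwise they span a plane of bounded solutions. The adjoint solution that decays at $+\infty$ annihilates this plane under \eqref{e:pairing}, and so does the one that decays at $-\infty$. The annihilator is one dimensional, so these two solutions are proportional. Their complex conjugate is a localized solution of \eqref{e:dual}.
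\end{proof}

In the next two subsections, $\nu=i\sigma$ with $\sigma\in\R\setminus\{0\}$.

\subsection{Analysis of the Direct Problem}

\begin{proposition}\label{P:direct}
Problem \eqref{e:direct} has no nonzero localized solution.
\end{proposition}

\begin{proof}
Let $(F,f)$ be localized, and put $\cI=\Im(F\bar f)/\sigma$.

\emph{Step 1: three identities.} Multiply \eqref{e:direct} by $\bar f$ and take imaginary parts. This gives
\[
\mathcal J'=\tfrac12\theta'|F|^2,\qquad \mathcal J:=\sigma^{-1}\Im(f'\bar f)-\tfrac12|f|^2+\tfrac12\theta|F|^2 .
\]
Since $x\theta'\ge0$ and $\mathcal J(\pm\infty)=0$, we have $\mathcal J\le0$. Multiplying instead by $\bar F$ and taking imaginary parts gives
\begin{equation}\label{e:I}
\cI''-V\cI=-M\mathcal J+\tfrac32b|F|^2+\tfrac12M|f|^2-(\Re f\bar F)' .
\end{equation}
Next let $\rho=-\psi'/v$, $\xi=vf-\psi'F$ and $h=\psi'f'-Wf$. Then
\[
h'=\nu\psi'(f'-bF),\qquad vh=\psi'\xi'-W\xi,\qquad (F/v)'=M\xi/v^2 .
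\]
Multiply the first of these by $\bar F/v$, integrate by parts, and take real parts. We obtain
\begin{equation}\label{e:virial}
\int\mathfrak m\,|\xi/v|^2+\sigma^2\int\rho'\cI=0,\qquad
\rho'=\frac{MR}{v^2}-\frac Wv,\quad \mathfrak m=\frac32M\rho'-\frac{mM^2R}{2\phi v}.
\end{equation}

\emph{Step 2: a quadratic form.} Let $\Omega=C_0\varpi(\phi)$, with $C_0>0$ to be chosen, and let $G=\Omega_\phi+\Omega/2v$. Integrate \eqref{e:I} against $\Omega$, discard the term $-M\mathcal J\ge0$, add $-\frac12\int(\psi'G|F|^2)'=0$, and complete the square in $f$. The result is
\[
\int(\Omega''-V\Omega)\cI\ge\frac12\int\Gamma|F|^2,\qquad \Gamma:=3\Omega b-WG-MRG_\phi-\frac{MR\Omega}{4v^2}.
\]
Put $r=\rho'-\Omega''+V\Omega$. Since $\sigma\cI=\Im(F\bar\xi/v)$, identity \eqref{e:virial} yields
\[
\int\Big(\mathfrak m|\xi/v|^2+\sigma r\,\Im(F\bar\xi/v)+\tfrac12\sigma^2\Gamma|F|^2\Big)dx\le0 .
\]
The proposition therefore follows if, at every point,
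\begin{equation}\label{e:posdef}
\mathfrak m>0,\qquad r^2<2\mathfrak m\Gamma .
\end{equation}

\emph{Step 3: reduction to two values of $\eta$.} We have $\Omega''=MR(M\Omega_\phi)_\phi+M\Omega_\phi W$. Thus, for fixed $\phi>1$, the quantities $\mathfrak m,r,\Gamma$ are affine in $\eta$. Condition \eqref{e:posdef} says that a symmetric matrix is positive definite, which is a convex condition. Along the wave $0<\eta\le\eta_*(\phi)$, so it suffices to check $\eta=0$ and $\eta=\eta_*(\phi)$. By Lemma \ref{L:A1}, we may choose $C_0$ so that $\Lambda=M\Omega$ satisfies
\begin{equation}\label{e:window}
\frac{2(2+m)}3\,\frac{X-1}{4+6\tau+X}<\Lambda\le\frac43X,\qquad
\Lambda k^2\tau^2\le D\Big(9+k\tau+\frac32D\Big).
\end{equation}

At $\eta=0$ we have $R=\varpi^2$ and $\Omega''=V\Omega$. Using $\varpi_\phi=\varpi/(vX)$, we find
\[
r=b(X-1),\quad \Gamma=\Omega b\Big(1+s\tau+\frac X4\Big),\quad
\frac{\mathfrak m}{Mb}=\frac32(X-1)-\frac m2\tau X\ge\frac{3(X-1)}{2+m},
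\]
where the inequality comes from Lemma \ref{L:elem}(a). The first bound in \eqref{e:window} now gives \eqref{e:posdef}.

At $\eta=\eta_*$ we have $R=0$ and $W=-bvD$, so
\[
\mathfrak m=\tfrac32MbD,\quad \Gamma=\Omega b\Big(3+\frac D2+\frac DX\Big),\quad r=b\Big(D+\frac{\Lambda D}X-\Lambda\chi\Big),
\]
where $\chi=n\tau+n\eta_*/\phi-1$. From $1/q\le\eta_*\le1/n$ and Lemma \ref{L:elem}(c) we get $0\le\chi\le k\tau$. We must show that
\[
(r/b)^2<\Lambda D\big(9+\tfrac32D+3D/X\big).
\]
If $r<0$, then $(r/b)^2\le\Lambda k\tau(\Lambda k\tau-D)$, and the last bound in \eqref{e:window} applies. If $r\ge0$, then $\Lambda\le\frac43X$ and $X\ge1$ give
\[
(r/b)^2\le D^2(1+\Lambda/X)^2\le D\big(D+3\Lambda D/X+\tfrac13\Lambda D\big).
\]
It remains to see that $D<\Lambda(9+\frac76D)$. This holds because $X-1\ge D$ and \eqref{e:window} give $\Lambda>\frac43D/(11+D)$.
\end{proof}

\subsection{Analysis of the Adjoint Problem}

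\begin{proposition}\label{P:dual}
Problem \eqref{e:dual} has no nonzero localized solution.
\end{proposition}

\begin{proof}
Let $(F,f)$ be localized.

\emph{Step 1: a new potential.} Put $\varsigma=\eta(1-b)$, $\ell=\phi'/v$ and $\hat a=a+\ell'$, and define
\[
h=\psi'f'-Wf,\qquad \Theta=h/\nu-\psi'f+vF,\qquad g=f'-\ell f-(M/v)\Theta .
\]
From $h'=\nu\psi'(f'-MF)$ and $bv-W=\varsigma$ we obtain
\begin{equation}\label{e:new}
\Theta'=\varsigma f,\qquad (h/v)'=\nu\psi'g/v,\qquad g'=\nu g-\hat af-(M/v)'\Theta .
\end{equation}
For $\nu=0$, these equations are solved by $f=\psi'$, $\Theta=\Theta_0:=\eta p$ and $g=-\mu/v$, where
\[
\mu=M(R+\Theta_0)-Wv,\qquad \mu_\phi=av/M+M_\phi(R+\Theta_0)>0 .
\]
In particular $\mu>0$, and $\mu\asymp\Theta_0\asymp v^2$. We subtract this solution by setting
\[
\Phi=\Theta/\Theta_0,\qquad \xi=f-\psi'\Phi,\qquad \kappa=g+(\mu/v)\Phi .
\]
With $e_0=\varsigma/\Theta_0$, we have
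\begin{gather*}
\Phi'=e_0\xi,\qquad \xi'=\kappa+(\ell-e_0\psi')\xi,\qquad \kappa'=\nu g+(e_0\mu/v-\hat a)\xi,\\
h=\psi'\kappa+(\ell\psi'-W)\xi .
\end{gather*}

\emph{Step 2: the virial identity.} Let $\rho=-\psi'/\mu$ and
\[
\mathcal H=\rho\left(|\kappa|^2+\hat a|\xi|^2\right)+2\Re(\bar\Phi h/v).
\]
Since $\Phi=O(e^{-(\gamma'-\gamma)|x|})$ and $\kappa,\xi,h/v=O(e^{-\gamma'|x|})$, we have $\mathcal H(\pm\infty)=0$. In $\mathcal H'$, the terms containing $\nu$ cancel because $\rho\mu=-\psi'$, and so do the terms containing $\Re\kappa\bar\xi$. We simplify what remains by using
\[
(\ell\psi'-W)/v=(\rho\mu/v)'=\rho'\mu/v+\rho\hat a\psi'+\rho(M/v)'\Theta_0 .
\]
The result is
\begin{equation}\label{e:H}
\mathcal H'=\rho'|\kappa|^2+\hat A|\xi|^2,\qquad
\hat A=\rho'\Big(\hat a+\frac{2e_0\mu}v\Big)+\rho\Big(\hat a'+2\ell\hat a+2\varsigma\Big(\frac Mv\Big)'\Big).
\end{equation}

\emph{Step 3: signs.} Introduce
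\[
z=\eta q,\quad Z=1-z,\quad Y=\frac R{\theta v^2},\quad U=\frac\mu{bv^2},\quad A=\frac a{Mb}=n\tau+z\varrho,\quad A_1=A+m\tau Z .
\]
Then $W=bvZ$, $U=Y+z/E-Z$ and $\mu_\phi=bv(A_1+m\tau U)$. Also
\[
e_0=ME/v,\qquad \ell'=Mb\left(Z-(1-m\tau)Y\right),\qquad \ell'+\ell^2=Mb-\varsigma M/v+mM^2R/(\phi v).
\]
Substituting these into \eqref{e:H} gives, for $x\ne0$,
\[
\rho'=\frac{Y\Delta}{vU},\qquad \hat A=\frac{MbY}{vU}\left(\Delta\,\mathcal C-\mathcal K\right),
\]
where
\begin{equation}\label{e:DCK}
\left\{\begin{aligned}
\Delta&=m\tau+A_1/U-Z/Y,\\
\mathcal C&=A_1+(2E-1+m\tau)U+(1-m\tau)z/E,\\
\mathcal K&=\tau\left[2n+3m-(n+1-m)A\right]-z(1-\varrho+m\tau)-m\tau Y\left(1-(2m-1)\tau\right).
\end{aligned}\right.
\end{equation}
Lemma \ref{L:A2} shows that $\Delta>0$ and $\Delta\mathcal C\ge\mathcal K$. Integrating \eqref{e:H} therefore gives $\kappa\equiv0$. Then $\xi$ is a multiple of the unbounded function $v/\Theta_0$, so $\xi\equiv0$. It follows that $\Phi$, $f$ and $F$ all vanish.
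\end{proof}

\subsection{Proof of Theorem \ref{T:linear}}

Choose $c_1\in(n,c)$ in the range covered by \cite{SW08}, and take $\alpha$ small for all speeds in $[c_1,c]$. The following statements hold uniformly on this interval.

By Lemma \ref{L:S}, $D\cP(\psi)$ is bounded from $L^2_\alpha$ to $H^1_\alpha$, and $D\cP(\psi)-D\cP(0)$ is compact on $L^2_\alpha$. By \eqref{e:ess}, there is $\beta_1\in(0,\alpha c_1)$ such that $\lambda-\cA_c$ is Fredholm of index zero for $\Re\lambda\ge-\beta_1$. On this half plane, the Fourier transform shows that $(\lambda-c\partial_x)^{-1}$ is bounded on $L^2_\alpha$ and has norm $O(1/|\lambda|)$ from $H^1_\alpha$ to $L^2_\alpha$. Hence $(\lambda-\cA_c)^{-1}$ exists and is uniformly bounded for large $|\lambda|$. The spectrum in the half plane thus consists of finitely many eigenvalues of finite multiplicity in a fixed bounded set.

By Lemma \ref{L:reversible} and Propositions \ref{P:direct} and \ref{P:dual}, none of them is a nonzero imaginary number. If $\cA_cf=0$, then $f''=Vf$ and $f$ decays at $+\infty$, so $f$ is a multiple of $\psi'$. Differentiating $\cP(\psi_c)+c\psi_c'=0$ gives $\cA_c\partial_c\psi_c=-\psi_c'$. Differentiating the identity $\langle\cN'(w),\cP(w)+cw_x\rangle=0$ at $w=\psi_c$ gives
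\begin{equation}\label{e:adjker}
\langle\cN'(\psi_c),\cA_cf\rangle=0 .
\end{equation}
By Lemma \ref{L:slope}, $\partial_c\psi_c$ is therefore not in the range of $\cA_c$. So $0$ has algebraic multiplicity exactly two at every speed.

The operator $\cA_c$ depends continuously on $c$ as a map $H^1_\alpha\to L^2_\alpha$. It follows that the number of eigenvalues with $\Re\lambda>0$, counted with multiplicity, is locally constant in $c$. It is zero at $c_1$, hence on all of $[c_1,c]$.

Finally, the resolvent of $\cA_c$ restricted to the range of $1-\Pi$ is bounded on a half plane $\Re\lambda\ge-\beta_0$ with $\beta_0>0$. For a semigroup on a Hilbert space, such a bound implies decay at rate $\beta_0$ \cite{Pr84}. This gives the estimate in $L^2_\alpha$. It passes to $H^1_\alpha$, whose norm is equivalent to the graph norm of $\cA_c$. \qed

\section{Proof of Theorem \ref{T:main}}\label{S:nonlinear}

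Fix $c_\flat\in(n,c_*)$, then $K$ large, then $\alpha$ small, and put $\kappa_0=\alpha/4$. In particular, $3\alpha$ is smaller than the decay rate of each of the $N$ waves. It suffices to prove the theorem for $w$, since the hypothesis gives $\|w(0)-\sum_j\psi_{c_j^0}(\cdot-x_j^0)\|\le C\eps$.

\subsection{Decomposition}

For $1\le j<N$, let
\[
y_j(t)=\tfrac12(x_j^0+x_{j+1}^0)+\tfrac12(c_j^0+c_{j+1}^0)t,\qquad \omega_j=\omega(\cdot-y_j).
\]
Let $\chi$ be a smooth step from $0$ to $1$ with $\chi'$ supported in $[-1,1]$. Put $\chi_j=\chi(\cdot-y_j)$, $\chi_0=1$, $\chi_N=0$, and $w_j=(\chi_{j-1}-\chi_j)w$. The pair $(\chi_{j-1}-\chi_j)\cS(w)$ solves \eqref{e:system} for $w_j$, up to sources of size $|w|+|\cS(w)|$ supported within distance one of $y_{j-1}$ and $y_j$. By \eqref{e:elliptic} and Lemma \ref{L:S},
\[
\partial_tw_j=\cP(w_j)+\cF_j^-+\cF_j^+,\qquad
\|\omega_{j-1}^{-1}\cF_j^-\|\le C,\qquad \|\omega_j^{-1}\cF_j^+\|\le C\|\omega_jw\|,
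\]
with $\cF_1^-=\cF_N^+=0$. Define $r_j$ by
\[
\partial_tr_j=\cP(r_j)+\cF_j^+,\qquad r_j(0)=w_j(0)-\psi_{c_j^0}(\cdot-x_j^0),
\]
so that $\|r_j(0)\|\le C\eps$. By Lemma \ref{L:S} and Gronwall's inequality, $w_j-r_j$ is $C^1$ in time with values in $H^1_\alpha$. Let $\Pi_j$ be the projection of Theorem \ref{T:linear} at speed $c_j^0$. The implicit function theorem gives $C^1$ functions $c_j(t),x_j(t)$ with
\[
w_j(t,\cdot+x_j)=\psi_{c_j}+\tilde r_j+g_j,\qquad \tilde r_j=r_j(t,\cdot+x_j),\qquad \Pi_jg_j=0,\qquad g_j(0)=0 .
\]
Write $f_j=\tilde r_j+g_j$, $\Psi=\sum_j\psi_{c_j}(\cdot-x_j)$ and $f=w-\Psi=\sum_jf_j(\cdot-x_j)$.

Fix a small $\delta>0$, and suppose that on $[0,T]$
\begin{equation}\label{e:boot}
\|r_j\|+\|g_j\|+\|g_j\|_\alpha+|c_j-c_j^0|+|\dot x_j-c_j^0|\le\delta\qquad\text{for all }j .
\end{equation}
The curves $x_i$ and $y_j$ then separate linearly, and
\[
e^{-\alpha|x_i-y_j|}\le\epsilon(t):=\eps^2e^{-\kappa_2t}
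\]
for some $\kappa_2>0$. We will bound the left side of \eqref{e:boot} by $C\eps$. Put
\[
\mathcal Y_j=\int_0^T\|\omega_jw\|^2dt\quad(1\le j<N),\qquad \mathcal Y_0=\mathcal Y_N=0 .
\]

\subsection{Orbital Stability}

\emph{The part $r_j$.} Differentiate $\int(1+\vartheta(x-y_j)+\vartheta(x-x_j))\,\mathfrak n(r_j)\,dx$, omitting the middle term if $j=N$, and use Lemma \ref{L:flux} with $\Psi=0$. The forcing contributes at most $C\|\omega_jr_j\|\,\|\omega_jw\|$. After absorbing this term, we get
\begin{equation}\label{e:r}
\sup_{[0,T]}\|r_j\|^2+\int_0^T\|\omega\tilde r_j\|^2dt\le C(\eps^2+\mathcal Y_j).
\end{equation}

\emph{The part $g_j$.} Dropping the index $j$, we have
\begin{align*}
g_t&=\frac{\dot x}{c^0}\cA_{c^0}g+(\dot x-c)\psi_c'-\dot c\,\partial_c\psi_c+\mathcal R,\\
\mathcal R&=\cP(\psi_c+\tilde r+g)-\cP(\psi_c)-\cP(\tilde r)-\frac{\dot x}{c^0}D\cP(\psi_{c^0})g+\cF^-(\cdot+x).
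\end{align*}
The interaction $\cP(\psi_c+\tilde r)-\cP(\psi_c)-\cP(\tilde r)$ is an average of terms $D^2\cP[\psi_c,\tilde r]$. We estimate it by Lemma \ref{L:S} with weights $e^{\alpha x}/\omega$ and $\omega$. The same lemma handles the terms containing $g$, and we obtain
\[
\|\mathcal R\|_\alpha\le Ch,\qquad h:=\delta\|g\|_\alpha+\|\omega\tilde r\|+\epsilon(t).
\]
Applying $\Pi$ to the equation gives
\begin{equation}\label{e:mod}
|\dot c|+|\dot x-c|\le Ch .
\end{equation}
Now apply $1-\Pi$, use $x(t)/c^0$ as the time variable, and invoke Theorem \ref{T:linear}. This gives $\|g(t)\|_\alpha\le C\int_0^te^{-\beta_0(t-t')/2}h(t')\,dt'$. For small $\delta$, Young's inequality and \eqref{e:r} yield
\begin{equation}\label{e:g}
\sup_{[0,T]}\|g_j\|_\alpha^2+\int_0^T\|g_j\|_\alpha^2dt\le C(\eps^2+\mathcal Y_j).
\end{equation}

\emph{The speeds.} Let $\mathcal E_j=\cN(\psi_{c_j})+\langle\cN'(\psi_{c_j}),f_j\rangle$. In $\dot{\mathcal E}_j$, the two terms $\pm\dot c_j\partial_c\cN$ cancel. The other terms of first order vanish, by \eqref{e:adjker} and because $\langle\cN'(\psi_c),\psi_c'\rangle=0$. Since $\cN'(\psi_c)$ decays like $v$, Lemma \ref{L:S} gives
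\[
|\dot{\mathcal E}_j|\le C\left(\|\omega f_j\|^2+(|\dot c_j|+|\dot x_j-c_j|)\|\omega f_j\|+\epsilon(t)\right).
\]
By \eqref{e:r}, \eqref{e:mod} and \eqref{e:g},
\begin{equation}\label{e:E}
\int_0^T|\dot{\mathcal E}_j|\,dt\le C(\eps^2+\mathcal Y_j).
\end{equation}

\emph{Closing the estimates.} Let $\vartheta_j=\vartheta(\cdot-y_j)$ for $1\le j<N$, let $\vartheta_0=1$, and put $I_j=\int\vartheta_j\mathfrak n(w)\,dx$. Expanding about $\Psi$ and using the convexity of $\mathcal G$, we get
\begin{equation}\label{e:expand}
I_j=\sum_{i>j}\mathcal E_i+\mathcal D_j+O(\eps^2),\qquad \mathcal D_j\asymp\int\vartheta_j(f^2+f_x^2)\,dx .
\end{equation}
The quantity $I_0$ is conserved. For $j\ge1$, Lemma \ref{L:flux} gives $\dot I_j\le-\frac\alpha2\kappa_1\|\omega_jw\|^2+C\epsilon(t)$. Combining this with \eqref{e:E}, we find
\[
\mathcal Y_j+\sup_{[0,T]}\mathcal D_j\le C\Big(\eps^2+\sum_{i>j}\mathcal Y_i\Big),\qquad 0\le j<N .
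\]
Downward induction on $j$ gives $\mathcal Y_j\le C\eps^2$ and, at $j=0$, $\|f\|\le C\eps$. Since $f_j(\cdot-x_j)=(\chi_{j-1}-\chi_j)f+O(\eps^2)$ in $H^1$, we also have $\|f_j\|+\|g_j\|\le C\eps$. By \eqref{e:E} and Lemma \ref{L:slope}, $|c_j-c_j^0|\le C\eps$, and then \eqref{e:mod} gives $|\dot x_j-c_j^0|\le C\eps$.

For $\eps$ small this improves \eqref{e:boot}. Hence the solution is global and all the bounds hold with $T=\infty$, which proves the orbital estimate.

\subsection{Asymptotic Stability}

The function $\|\omega\tilde r_j\|^2$ is integrable and Lipschitz in $t$, so it tends to zero. Since $h\in L^2(0,\infty)$, we also have $\|g_j\|_\alpha\to0$. Thus $f\to0$ in $H^1$ on every bounded neighborhood of each $x_j(t)$. By \eqref{e:E}, Lemma \ref{L:slope} and \eqref{e:mod}, both $c_j$ and $\dot x_j$ converge to a limit $c_j^+$.

Fix a large $R_0$, put $x_0(t)=c_*t-R_0$, and let
\[
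\mathfrak r_j=\limsup_{t\to\infty}\|f(t)\|^2_{H^1(x>x_j(t))}\qquad(1\le j\le N).
\]
By the local convergence, $\mathfrak r_j$ is unchanged if $x_j$ is shifted by a constant. Define $\mathfrak r_0$ in the same way on $x>c_*t$.

Given $0\le j\le N$ and a large time $T$, let $y(t)$ be the line of speed $c_\flat$ with $y(T)=x_j(T)+R_0$. If $j<N$, follow it backward to the time $T'$ at which $y=x_{j+1}-R_0$. Note that $T'\to\infty$ as $T\to\infty$. If $j=N$, take $T'=0$. On $[T',T]$ the distance from $y$ to each wave is at least $R_0$ and grows linearly away from one of the endpoints. Therefore, by Lemma \ref{L:flux}, $I=\int\vartheta(x-y)\,\mathfrak n(w)\,dx$ satisfies
\[
I(T)\le I(T')+Ce^{-\alpha R_0}.
\]
If $j=N$, then $y(0)\to\infty$ and $I(0)\to0$ as $T\to\infty$. If $j<N$, expand both sides as in \eqref{e:expand}. The limits $\sum_{i>j}\cN(\psi_{c_i^+})$ cancel. We conclude that
\[
\mathfrak r_N\le Ce^{-\alpha R_0},\qquad \mathfrak r_j\le C\mathfrak r_{j+1}+Ce^{-\alpha R_0}.
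\]
Letting $R_0\to\infty$ gives $\mathfrak r_0=0$. This completes the proof of Theorem \ref{T:main}. \qed

\appendix
\section{Two Elementary Inequalities}

\begin{lemma}\label{L:A1}
There is $C_0=C_0(n,m)>0$ such that $\Lambda=C_0M\varpi$ satisfies \eqref{e:window} for all $\phi>1$.
\end{lemma}

\begin{proof}
\emph{A lower bound for $D$.} We claim that
\begin{equation}\label{e:barrier}
D\ge\underline D:=\tfrac k6L_\beta\qquad\text{whenever}\quad 0\le\beta\le\min(1,\,s-2,\,2k/3).
\end{equation}
Differentiating $1+D=q\varpi^2/2p$ and using Lemma \ref{L:elem}(c), we get
\[
\frac{\phi D_\phi}{1+D}+\frac{2D}{\tau X}=\frac{\phi q_\phi}q\ge\frac{k\phi}{\phi+1}.
\]
On the other hand, $L_\beta\le v$ and Lemma \ref{L:elem}(b) give
\[
\frac{\phi\underline D_\phi}{1+\underline D}+\frac{2\underline D}{\tau X}
\le k\Big(\frac16+\frac{(\beta-k/6)L_\beta}{6+kL_\beta}+\frac13\Big)
\le k\Big(\frac12+\frac v{2(2+v)}\Big)=\frac{k\phi}{\phi+1}.
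\]
Both $D$ and $\underline D$ vanish at $\phi=1$, so \eqref{e:barrier} follows by comparison. Consequently, the last inequality in \eqref{e:window} holds as soon as
\begin{equation}\label{e:N}
\Lambda\tau^2\le L_\beta\Big(\frac3{2k}+\frac\tau6+\frac{L_\beta}{24}\Big).
\end{equation}

\emph{Preliminaries for $n\le3$.} Let $\Lambda_0=M\varpi$, so that
\[
\Lambda_0^2=2\int_1^\phi(y-1)y^{-n}(\phi^2/y)^mdy=\tau^2XM\phi^{1-k}.
\]
By \eqref{e:X} and Lemma \ref{L:elem}(b), $M\le X\le M\phi$. Hence
\[
\tau\sqrt M\le\Lambda_0\le\min(v,\tau X),\qquad \Lambda_0/(\tau X)\ge1/\phi .
\]
In particular, $\Lambda\le\frac43X$ if $C_0\le\frac43$. By Lemma \ref{L:elem}(a), the first inequality in \eqref{e:window} follows from
\begin{equation}\label{e:W}
\frac{\Lambda_0}\tau+(4+6\tau)\frac{\Lambda_0}{\tau X}>\frac{2(2+m)}{3C_0}\max(1,s/3).
\end{equation}

\emph{Case 1: $n\le3$ and $m\le2k/3$.} Take $\beta=m$ and $C_0=\frac43(1+m)^{-1/2}$. The right side of \eqref{e:W} is at most $(1+\frac m2)(1+\frac m3)\sqrt{1+m}$. By convexity in $m$, this is at most $1+1.83m$. The left side is at least $1+\frac m2\ln\phi+(4+6\tau)/\phi$. Now $(4+6\tau)/\phi\ge8/\max(\phi,3)$, so
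\[
\tfrac12\ln\phi+(4+6\tau)/\phi\ge\tfrac12(1+\ln16)>1.88 .
\]
This proves \eqref{e:W}. Next let $J_i=\int_1^\phi y^{-i-m}dy$. Then $L_m=MJ_1$, $J_2\ge\tau/(1+m)$ and $\varpi^2\le2(J_1-J_2)\le J_1^2/2J_2$. Thus
\[
\Lambda\tau^2\le\tfrac{2\sqrt2}3\tau^{3/2}L_m\le\tfrac{23}{24}\tau L_m ,
\]
which gives \eqref{e:N}, because $k\le2$ and $L_m\ge\tau$.

\emph{Case 2: $m>2k/3$.} Here $k<\frac32$ and $m>\frac23$. Take $\beta=\frac23$ and $C_0=\frac35$. The right side of \eqref{e:W} is less than $35/9$. By the arithmetic--geometric mean inequality, the left side is at least $4\phi^{(m+1-k)/2}\ge4$. To check \eqref{e:N}, write $\phi=y^3$. Then $L_\beta=\frac32(y^2-1)$ and $\Lambda\le\frac35v\le\frac25(y+\frac12)L_\beta$. It suffices that $\frac25(y+\frac12)\le1+\frac1{16}(y^2-1)$. This is the true inequality $y^2-6.4y+11.8\ge0$.

\emph{Case 3: $3<n\le5$.} Let $Q=\varpi/\varpi(\infty)\le1$. Take $\beta=1$, and choose $C_0$ so that $\Lambda=4MQ/(3(1+m))$. Then $\Lambda\le\frac43M\le\frac43X$. Moreover,
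\[
\frac{\Lambda\tau^2}v\le\frac{4\tau(1-\tau+m\tau)}{3(1+m)}\le\max\Big(\frac13,\frac{2\tau}3\Big)\le\frac38+\frac\tau6+\frac v{24},
\]
where the last step is checked separately for $\tau\le\frac34$ and $\tau\ge\frac34$. This gives \eqref{e:N}.

Next let $y=1-1/X$. Lemma \ref{L:elem}(a) gives $3y\le s\tau$, so
\[
vX(Q-y)_\phi=Q+2y-s\tau\le Q-y .
\]
Since $Q-y\to0$ as $\phi\to\infty$, it follows that $Q\ge y$. The first inequality in \eqref{e:window} thus follows from
\[
M(4+6\tau)/X>(1+m)(1+m/2)-M .
\]
By \eqref{e:X}, $X\le M\phi(\phi^2+2\phi+3)/6$. Also $M\ge1+m\ln\phi+\frac12m^2\ln^2\phi$. It therefore suffices to show that
\[
g_1(\phi):=\frac{6(10\phi-6)}{\phi^2(\phi^2+2\phi+3)}>g_2(\phi):=\big(\tfrac32-\ln\phi\big)_++\tfrac12\big(1-\ln^2\phi\big)_+ .
\]
Both functions are nonincreasing, and $g_2=0$ for $\phi\ge4.5$. The claim follows from
\begin{gather*}
g_1(1.8)>2=g_2(1),\qquad g_1(2.5)>1.25>g_2(1.8),\\
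g_1(3.3)>0.7>g_2(2.5),\qquad g_1(4.5)>0.35>g_2(3.3).\qedhere
\end{gather*}
\end{proof}

\begin{lemma}\label{L:A2}
At every point $x\ne0$ of a solitary wave, the quantities \eqref{e:DCK} satisfy $\Delta>0$ and $\Delta\mathcal C\ge\mathcal K$.
\end{lemma}

\begin{proof}
Let $\langle\cdot\rangle$ denote the mean against $(y-1)y^{-s}dy$ on $(1,\phi)$. Since $R_\phi=2\theta vZ$ and $(\mu/M)_\phi=\theta vA_1$, we have
\[
Y=X\langle Z\rangle,\qquad U=\tfrac12X\langle A_1\rangle .
\]
As functions of $\phi$, $Z$ is decreasing and $A=n(v+\eta)/\phi$ is increasing. Recall also that $1-\varrho\ge\tau$.

\emph{Case 1: $Z>0$.} The quotient $A_1/Z$ increases on $(1,\phi)$, so $Z/Y\le A_1/2U$. Hence $\Delta\ge m\tau+A_1/2U>0$. Also $\langle A_1\rangle\le A+m\tau\le\frac snA_1$, so $A_1/2U\ge n/(sX)$. Therefore
\[
\Delta\mathcal C\ge A_1(m\tau+\Xi),\qquad \Xi:=E-\frac12+\frac{m\tau}2+\frac n{sX}>0 .
\]
Using $Y\ge Z$ and $m(2m-1)\le m^2$, we get
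\[
\mathcal K\le m\tau A_1+\tau\left[2s-z-(n+1)A\right].
\]
Put $\Xi_1=2-n(n+1)\tau/s$. Since $A_1\ge\tau(s-mz)$ and $A=n\tau+z\varrho$, it suffices to show that
\begin{equation}\label{e:Xi}
(s-mz)\,\Xi\ge s\,\Xi_1-z\left(1+(n+1)\varrho\right).
\end{equation}
By Lemma \ref{L:elem}(a) and (d),
\[
s(\Xi-\Xi_1)\ge\frac{n-m}2+\tau\Big[n(n+1)-2\varkappa s+\frac{ms}2-n\max(1,s/3)\Big].
\]
The right side is affine in $\tau$ and positive at $\tau=0$. At $\tau=1$ it equals $\frac12(1-m)(2-m)\ge0$ when $n=2$, and its derivative in $n$ is at least $2n+\frac32-\frac{4n+5}3>0$. Thus $\Xi\ge\Xi_1$. If $\Xi_1\le0$, then \eqref{e:Xi} is obvious. Otherwise it follows from $m\Xi_1\le2-n\tau\le1+\varrho$.

\emph{Case 2: $Z\le0$.} Now $z\ge1$, and $A\ge n\tau+\varrho\ge1+k\tau/2$ by Lemma \ref{L:elem}(c). Also $U=Y+z/E+|Z|$, so $Y\le U$ and $EU\ge z=1+|Z|$. Let $E_1=E-1+m\tau$, which is nonnegative by Lemma \ref{L:elem}(d). Then
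\[
\Delta\ge m\tau+A/U>0,\qquad \mathcal C\ge A+1+E_1U,\qquad \mathcal K\le\tau\left[2s-1-(n+1-m)A\right].
\]
Consequently,
\begin{align*}
\Delta\mathcal C-\mathcal K&\ge\tau\left[(n+1)A+1-2n-m\right]+E_1\\
&\ge1-(n-2+2\varkappa)\tau+\tfrac12(n^2-1)\tau^2 .
\end{align*}
This quadratic is positive, because $n-2+2\varkappa=\max(n,\frac43n-1)$ has square less than $2(n^2-1)$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BR86} V.~Barcilon and F.~M.~Richter. Nonlinear waves in compacting media. \emph{J. Fluid Mech.} 164 (1986), 429--448.
\bibitem{EM04} K.~El Dika and Y.~Martel. Stability of $N$ solitary waves for the generalized BBM equations. \emph{Dyn. Partial Differ. Equ.} 1 (2004), 401--437.
\bibitem{H96} S.~E.~Harris. Conservation laws for a nonlinear wave equation. \emph{Nonlinearity} 9 (1996), 187--208.
\bibitem{JP} M.~A.~Johnson and W.~R.~Perkins. Modulational instability of viscous fluid conduit periodic waves. arXiv:1904.06348.
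\bibitem{LHE14} N.~K.~Lowman, M.~A.~Hoefer and G.~A.~El. Interactions of large amplitude solitary waves in viscous fluid conduits. \emph{J. Fluid Mech.} 750 (2014), 372--384.
\bibitem{MLASH16} M.~D.~Maiden, N.~K.~Lowman, D.~V.~Anderson, M.~E.~Schubert and M.~A.~Hoefer. Observation of dispersive shock waves, solitons, and their interactions in viscous fluid conduits. \emph{Phys. Rev. Lett.} 116 (2016), 174501.
\bibitem{M06} Y.~Martel. Linear problems related to asymptotic stability of solitons of the generalized KdV equations. \emph{SIAM J. Math. Anal.} 38 (2006), 759--781.
\bibitem{MMT02} Y.~Martel, F.~Merle and T.-P.~Tsai. Stability and asymptotic stability in the energy space of the sum of $N$ solitons for subcritical gKdV equations. \emph{Comm. Math. Phys.} 231 (2002), 347--373.
\bibitem{MW96} J.~R.~Miller and M.~I.~Weinstein. Asymptotic stability of solitary waves for the regularized long-wave equation. \emph{Comm. Pure Appl. Math.} 49 (1996), 399--441.
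\bibitem{Mi09} T.~Mizumachi. Asymptotic stability of lattice solitons in the energy space. \emph{Comm. Math. Phys.} 288 (2009), 125--144.
\bibitem{Mi13} T.~Mizumachi. Asymptotic stability of $N$-solitary waves of the FPU lattices. \emph{Arch. Ration. Mech. Anal.} 207 (2013), 393--457.
\bibitem{MPQ13} T.~Mizumachi, R.~L.~Pego and J.~R.~Quintero. Asymptotic stability of solitary waves in the Benney--Luke model of water waves. \emph{Differential Integral Equations} 26 (2013), 253--301.
\bibitem{OC86} P.~Olson and U.~Christensen. Solitary wave propagation in a fluid conduit within a viscous matrix. \emph{J. Geophys. Res.} 91 (1986), 6367--6374.
\bibitem{PW94} R.~L.~Pego and M.~I.~Weinstein. Asymptotic stability of solitary waves. \emph{Comm. Math. Phys.} 164 (1994), 305--349.
\bibitem{Pr84} J.~Pr\"uss. On the spectrum of $C_0$-semigroups. \emph{Trans. Amer. Math. Soc.} 284 (1984), 847--857.
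\bibitem{SS84} D.~R.~Scott and D.~J.~Stevenson. Magma solitons. \emph{Geophys. Res. Lett.} 11 (1984), 1161--1164.
\bibitem{SSW07} G.~Simpson, M.~Spiegelman and M.~I.~Weinstein. Degenerate dispersive equations arising in the study of magma dynamics. \emph{Nonlinearity} 20 (2007), 21--49.
\bibitem{SW08} G.~Simpson and M.~I.~Weinstein. Asymptotic stability of ascending solitary magma waves. \emph{SIAM J. Math. Anal.} 40 (2008), 1337--1391. arXiv:0801.0463.
\bibitem{SWR08} G.~Simpson, M.~I.~Weinstein and P.~Rosenau. On a Hamiltonian PDE arising in magma dynamics. \emph{Discrete Contin. Dyn. Syst. Ser. B} 10 (2008), 903--924.
\end{thebibliography}

\end{document}
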